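# The mean-field limit for Newtonian and Coulomb point particles in three dimensions, with fixed or vanishing noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Langevin particles in $\mathbb R^3$ interacting through the exact force $\pm x/|x|^3$, with mean-field scaling and no cutoff. We prove propagation of chaos for both signs, on every finite time interval, in total variation on path space and with an algebraic rate. This derives the gravitational Vlasov–Poisson–Fokker–Planck equation from point masses. The noise amplitude may vanish like $N^{-\gamma}$ with $\gamma<1/9$, and the limit is then the three-dimensional Vlasov–Poisson equation. The proof uses a separate Girsanov change of measure for each possible history of close encounters.

## 1. Introduction

Let $K(x)=\kappa x/|x|^3=-\nabla\Phi(x)$ with $\Phi(x)=\kappa/|x|$. The sign $\kappa=1$ gives the Coulomb force and $\kappa=-1$ gives gravity. The particles $Z_i=(X_i,V_i)\in\mathbb R^6$ solve

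$$dX_i=V_i\,dt,\qquad dV_i=\Big(\frac1N\sum_{j\ne i}K(X_i-X_j)-\beta V_i\Big)dt+\sigma\,dB_i. \tag{1}$$

The $B_i$ are independent Brownian motions. The $Z_i(0)$ are independent of them and i.i.d. with density $f_0$. System (1) has a unique maximal solution, which we do not assume to be global. The expected limit is

$$\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((E-\beta v)f\big)=\tfrac{\sigma^2}2\Delta_vf,\qquad E=K*\rho,\quad \rho=\int f\,dv. \tag{2}$$

This is the Vlasov–Poisson–Fokker–Planck (VPFP) equation if $\sigma>0$, and the Vlasov–Poisson equation if $\sigma=\beta=0$.

### Previous results

*With a cutoff.* Lazarovici and Pickl [16] derived Vlasov–Poisson with the force cut off at distance $N^{-1/3+\varepsilon}$. Feistl-Held and Pickl [8] reached $N^{-5/12+\varepsilon}$. For VPFP with a cutoff, see [6, 12].

*Without a cutoff, for weaker singularities.* Hauray and Jabin [11] treated forces of size $|x|^{-\alpha}$ with $\alpha<1$. Bresch, Duerinckx and Jabin [3] treated locally square-integrable forces, and Duerinckx and Jabin [7] the two-dimensional Coulomb force. Hao, Zhang and Zhao [10] obtained path-space estimates for a kinetic Kato class of forces.

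In three dimensions, Nam and Nguyen [17] reached every $\alpha<2$, for either sign, with vanishing noise. They describe the Coulomb case $\alpha=2$ as an outstanding open problem and suggest that repulsion may matter there.

*Without a cutoff, for the repulsive Coulomb force and fixed noise.* Building on Bresch, Jabin and Soler [4], Feng and Wang [9] proved the three-dimensional limit for short times. Jiang and Wu obtained total variation rates for fixed-time marginals, first for short times [14] and then on every interval $[0,T]$ [15]. In [15] the data are smooth and the exponent in the rate is of order $e^{-c_TT}$. These proofs use energy weights that require repulsion.

To my knowledge, two cases of the exact three-dimensional force were open: attraction with any noise, and vanishing noise with either sign.

### New results

Throughout, $f_0$ is a probability density with

$$f_0(z)\le Ae^{-|z|^2/A}. \tag{3}$$

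A *bounded solution* of (2) on $[0,T]$ is the family of laws $f_t$ of a process $\bar Z=(\bar X,\bar V)$ satisfying

$$d\bar X=\bar V\,dt,\qquad d\bar V=(E_t(\bar X)-\beta\bar V)\,dt+\sigma\,dB,\qquad \bar Z(0)\sim f_0, \tag{4}$$

where $E_t=K*\rho_t$, $\rho_t$ is the density of $\bar X(t)$, and $\sup_{t\le T}\|\rho_t\|_\infty<\infty$. The field $E$ is then bounded and log-Lipschitz. So, with $E$ regarded as given, (4) has a unique solution for every starting point and every noise path. Let $\bar Z_i$ be the solution driven by $B_i$ and started at $Z_i(0)$.

**Theorem 1.** *Let $T,A\ge1$, $0<a\le1/200$ and $\kappa=\pm1$. There is $N_0=N_0(T,A,a)$ such that the following holds for $N\ge N_0$. Assume (3) and*

$$0\le\beta\le A,\qquad N^{-1/9+12a}\le\sigma\le A,$$

*and let (2) have a bounded solution with $\sup_{t\le T}\|\rho_t\|_\infty\le A$.*

*(i) With probability at least $1-N^{-a/2}$, the solution of (1) exists on $[0,T]$, all interparticle distances stay at least $N^{-1-2a}$, and*

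$$\frac1N\sum_{i=1}^N\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\le N^{-1/9+11a}.$$

*(ii) For $1\le k\le N$, the laws of the paths on $[0,T]$ satisfy*

$$d_{\rm TV}\big(\mathrm{Law}(Z_1,\dots,Z_k),\ \mathrm{Law}(\bar Z)^{\otimes k}\big)\le kN^{-a/2}.$$

*A solution that does not exist on all of $[0,T]$ is assigned a cemetery value.*

**Corollary 2 (VPFP).** *Fix $\sigma>0$, $\beta\ge0$, either sign, and $f_0$ satisfying (3). For every $T$, conclusions (i) and (ii) hold with $a=1/200$ for all large $N$.*

**Corollary 3 (Vlasov–Poisson).** *Take either sign and assume (3). Let the Vlasov–Poisson equation have a bounded solution $f^\circ$ on $[0,T]$. Let $\sigma_N,\beta_N\to0$ with $\sigma_N\ge N^{-\gamma}$ for some $\gamma<1/9$. Then the solution of (1) exists on $[0,T]$ with probability tending to one, and in the 1-Wasserstein distance*

$$\sup_{t\le T}\mathcal W_1\Big(\frac1N\sum_i\delta_{Z_i(t)},f^\circ_t\Big)\to0\quad\text{in probability.}$$

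The solution $f^\circ$ exists for every $T$ and both signs if, for example, $f_0\in C_c^1$ [18].

Even in the repulsive case with fixed noise, Corollary 2 goes beyond [15]: it concerns whole paths, needs no smoothness of $f_0$, and has an exponent independent of $T$.

The exponents are not optimized. The short-time rate in [14] is better, and [17] allows smaller noise for its weaker singularities. The noiseless problem $\sigma=0$ is not settled here.

### Method

Budhiraja, Kira and Saha [5], following Sznitman [20] and Shiga and Tanaka [19], compute expectations for an interacting system by a Girsanov transformation to a decoupled one. Here $K\notin L^2_{\rm loc}$, and their expansion of the density is unavailable.

We therefore decouple only a cluster, consisting of some tagged particles and the particles linked to them by earlier close encounters. The singular forces inside the cluster are kept. They preserve phase-space volume whatever their sign. Encounters are declared at random, at a rate proportional to the squared force. The probability that the cluster has no further encounters then cancels the exponential cost of the change of measure.

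Several ingredients have precedents:

- Girsanov transformations on a few particles appear in [13].
- Backward clusters are classical for hard spheres; see [1].
- Keeping the internal singular dynamics of a subsystem is central to [4], and [15] splits the force into near and far parts.
- The $\sqrt{\log N}$ Gronwall argument comes from [16]. A division into good and bad particles is used in [8].

## 2. Setup

Constants $C,C_0,C_1,\dots$ depend only on $T$ and $A$. We always take $N$ large in terms of $T,A,a$. Put

$$R=N^a,\quad L=C_0\sqrt{\log N},\quad \delta=N^{-1/9},\quad \ell=\delta^3,\quad r=\delta^5,\quad b=\frac{L}{NR^2},$$

where $C_0\ge1$ is fixed in Lemma 7. Then

$$\sigma\ge R^{12}\delta,\qquad R^{22}\delta\le1,\qquad N\ell^3=1,\qquad N^{-4/3}\le b\le N^{-1}.$$

For $\varepsilon>0$ let $K_\varepsilon(x)=\kappa x/(|x|\vee\varepsilon)^3$. It satisfies $|K_\varepsilon(x)|\le(|x|\vee\varepsilon)^{-2}$ and

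$$|K_\varepsilon(x)-K_\varepsilon(y)|\le C|x-y|\big((|x|\vee\varepsilon)^{-3}+(|y|\vee\varepsilon)^{-3}\big). \tag{5}$$

For $\varepsilon\le1/2$, the field $E^\varepsilon_t=K_\varepsilon*\rho_t$ satisfies

$$\|E_t^\varepsilon\|_\infty\le C,\qquad \|E_t^\varepsilon-E_t\|_\infty\le C\varepsilon,\qquad \operatorname{Lip}(E_t^\varepsilon)\le C\log(1/\varepsilon). \tag{6}$$

**In Sections 2–5, $Z$ solves (1) with $K$ replaced by $K_b$.** This system is globally well posed, and it coincides with (1) as long as all distances are at least $b$. We will show that with high probability they remain so.

Define

$$G=K_b-K_\ell,\qquad e_t(x)=\frac1N\sum_jK_\ell(x-X_j(t))-E^\ell_t(x).$$

Then $G$ is bounded and Lipschitz, $G(0)=0$, and $|G(x)|\le|x|^{-2}\mathbf 1_{|x|\le\ell}$. The velocity equation reads

$$dV_i=\Big(E^\ell_t(X_i)+e_t(X_i)+\frac1N\sum_jG(X_i-X_j)-\beta V_i\Big)dt+\sigma\,dB_i. \tag{7}$$

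Let $D(t)=\sup_x\sum_j(2-|x-X_j(t)|/\ell)_+$. It is at least the largest number of particles in a ball of radius $\ell$, and at most twice the largest number in a ball of radius $2\ell$.

Let $\Omega_t$ be the event that, for all $s\le t$:

- **(B1)** $\max_i|Z_i(s)|\le R$;
- **(B2)** $\min_{i\ne j}|X_i(s)-X_j(s)|\ge b$;
- **(B3)** $D(s)\le R^4$;
- **(B4)** $\|e_s\|_\infty\le R^{11}\delta$.

All four quantities are continuous in $s$.

## 3. The cluster estimate

### Histories

Fix $t\in[0,T]$ and a nonempty set $S\subset\{1,\dots,N\}$ of *roots*. Put $M=\lceil4RT/r\rceil$, $t_n=nt/M$, and

$$q(x)=\min\{1,r^4/|x|^4\},\qquad q^n_{ij}=q(X_i(t_n)-X_j(t_n)).$$

Note that $\int q\le Cr^3$.

Given the trajectories, draw graphs $\mathcal G_1,\dots,\mathcal G_M$ on $\{1,\dots,N\}$. Each edge $ij$ is present in $\mathcal G_n$ independently, with probability $q^n_{ij}$. These graphs do not affect the dynamics.

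Set $S_{M+1}=S$. For $n=M,\dots,1$, let $S_n$ be the union of the components of $\mathcal G_n$ that meet $S_{n+1}$. The sequence $h=(S_1\supset\dots\supset S_{M+1})$ is the *history* of $(S,t)$. Write $I=S_1\setminus S$, and call $h$ *trivial* if $I=\emptyset$.

For $j\in I$ put $n(j)=\max\{n:j\in S_n\}$ and $\tau_j=t_{n(j)}$. For $j\in S$ put $\tau_j=t$. A history is determined by $I$ and the numbers $n(j)$.

For a fixed $h$, let $w(h)$ be its conditional probability given the trajectories, and put

$$\Pi_h=\prod_{n=1}^M\ \prod_{i\in S_n,\,j\notin S_n}(1-q^n_{ij}),\qquad Q_h=\sum_{n=1}^M\ \sum_{i\in S_n,\,j\notin S_n}q^n_{ij}.$$

The history equals $h$ exactly when two things happen for each $n$. No edge of $\mathcal G_n$ leaves $S_n$, and $\mathcal G_n$ contains a spanning forest of $S_n$ rooted at $S_{n+1}$. These conditions concern disjoint sets of edges. Hence

$$w(h)\le\Pi_h\le e^{-Q_h},\qquad w(h)\le\Pi_h\sum_\pi\prod_{j\in I}q^{n(j)}_{j\pi(j)}. \tag{8}$$

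The sum runs over all choices of the forests, and $\pi(j)\in S_{n(j)}$ denotes the parent of $j$.

For $s\in(t_{n-1},t_n]$ and $i\in S_n$, define the short-range force from outside the cluster by

$$g_i(s)=\frac1N\sum_{j\notin S_n}G(X_i(s)-X_j(s)).$$

Set $g_i(s)=0$ for $s>\tau_i$.

**Lemma 4.** *On $\Omega_t\cap\{\Pi_h>0\}$,*

$$\sum_{i\in S_1}\int_0^t|g_i|^2ds\le4R^3\delta^3Q_h.$$

*Proof.* Let $i\in S_n$ and $j\notin S_n$, and write $x=X_i-X_j$. Since $q^n_{ij}<1$, we have $|x(t_n)|>r$. A time step has length at most $r/(4R)$, so (B1) gives $|x(s)|\ge|x(t_n)|/2$ on $[t_{n-1},t_n]$. Thus

$$\int_{t_{n-1}}^{t_n}|G(x(s))|^2ds\le\frac r{4R}\cdot\frac{16}{|x(t_n)|^4}=\frac{4q^n_{ij}}{Rr^3}.$$

By (B3), at most $R^4$ terms of $g_i(s)$ are nonzero. So $|g_i|^2\le R^4N^{-2}\sum_{j\notin S_n}|G(X_i-X_j)|^2$. Sum over $i$ and $n$, and use $N^{-2}r^{-3}=\delta^3$. ∎

### The change of measure

Write $Z_S=(Z_i)_{i\in S}$, and $|\Gamma|$ for Lebesgue measure.

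**Proposition 5.** *There are constants $C,C_1$ such that, with $\vartheta=C_1R^4\delta$,*

$$\mathbb P\big(\Omega_t,\ Z_S(t)\in\Gamma,\ |I|\ge m\big)\le C^k\big(|\Gamma|+N^{-4k}\big)\vartheta^m$$

*for all $t\le T$, all $S$ with $|S|=k\ge1$, all $m\ge0$ and all Borel sets $\Gamma\subset\mathbb R^{6k}$.*

For large $N$ we have $\vartheta\le N^{-1/12}$ and $R^9\vartheta\le1$.

*Proof.* Fix a history $h$ with $|I|=m$ and a choice of forests $\pi$. These are deterministic objects. Put

$$Y=\mathbf 1_\Gamma(Z_S(t))\prod_{j\in I}q^{n(j)}_{j\pi(j)}\mathbf 1_{|V_j(\tau_j)|\le R}\in[0,1].$$

By (8) and (B1),

$$\mathbb P\big(\Omega_t,\ Z_S(t)\in\Gamma,\ |I|=m\big)\le\sum_{h,\pi}\mathbb E[\mathbf 1_{\Omega_t}\Pi_hY]. \tag{9}$$

*Step 1: decoupling.* For $i\in S_1$ let $u_i(s)=e_s(X_i(s))\mathbf 1_{s\le\tau_i}+g_i(s)$. Because $h$ is fixed, these processes are adapted. They are bounded for fixed $N$. Put

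$$\mathcal M=\frac1\sigma\sum_{i\in S_1}\int_0^tu_i\cdot dB_i,\qquad \langle\mathcal M\rangle=\frac1{\sigma^2}\sum_{i\in S_1}\int_0^t|u_i|^2ds,\qquad \Lambda=e^{-\mathcal M-\langle\mathcal M\rangle/2},$$

and let $d\tilde{\mathbb P}=\Lambda\,d\mathbb P$.

By Girsanov's theorem, the processes $\tilde B_i=B_i+\sigma^{-1}\int_0^\cdot u_i\,ds$ are independent Brownian motions under $\tilde{\mathbb P}$. They are independent of the initial data, whose law is unchanged. On $(t_{n-1},t_n]$ the particles $i\in S_n$ solve the closed system

$$dX_i=V_i\,ds,\qquad dV_i=\Big(E^\ell_s(X_i)+\frac1N\sum_{j\in S_n}G(X_i-X_j)-\beta V_i\Big)ds+\sigma\,d\tilde B_i. \tag{10}$$

*Step 2: Liouville's theorem.* We claim that

$$\tilde{\mathbb E}Y\le C^{k+m}|\Gamma|(R^3r^3)^m. \tag{11}$$

Condition on $\tilde B$. In the variables $(X_i,V_i-\sigma\tilde B_i)$, system (10) is an ODE with a Lipschitz vector field of divergence $-3\beta|S_n|$. Its flow over one time step therefore multiplies the supremum of a density by $e^{3\beta|S_n|t/M}$.

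Start with the initial density of the particles in $S_1$, which is at most $A^{k+m}$. For $n=1,\dots,M$, perform three operations:

1. Transport the current measure by the flow of (10).
2. Multiply it by the factors of $Y$ indexed by $j\in S_n\setminus S_{n+1}$.
3. Integrate out these particles.

In the third operation, bound the transported density by its supremum and integrate along the forest, leaves first. Each particle contributes a factor $|B(0,R)|\int q\le CR^3r^3$.

The result is a measure on $\mathbb R^{6k}$ with density at most $C^{k+m}(R^3r^3)^m$. Its mass on $\Gamma$ is $\tilde{\mathbb E}[Y\mid\tilde B]$. This proves (11).

*Step 3: the cost of decoupling.* Let $\lambda=\log N$. By Hölder's inequality and $0\le Y\le1$,

$$\mathbb E[\mathbf 1_{\Omega_t}\Pi_hY]\le(\tilde{\mathbb E}Y)^{1-1/\lambda}\Big(\mathbb E\big[\mathbf 1_{\Omega_t}\Pi_h^\lambda\Lambda^{1-\lambda}\big]\Big)^{1/\lambda}. \tag{12}$$

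Write

$$\Lambda^{1-\lambda}=e^{(\lambda-1)\mathcal M-(\lambda-1)^2\langle\mathcal M\rangle/2}\cdot e^{\lambda(\lambda-1)\langle\mathcal M\rangle/2}.$$

The first exponential has mean one. On $\Omega_t\cap\{\Pi_h>0\}$, (B4), Lemma 4 and $\sigma\ge R^{12}\delta$ give

$$\frac{\lambda^2}2\langle\mathcal M\rangle\le\frac{\lambda^2}{\sigma^2}\big(T(k+m)R^{22}\delta^2+4R^3\delta^3Q_h\big)\le k+m+Q_h.$$

Since $\Pi_h^\lambda\le e^{-Q_h}$, the last factor in (12) is at most $e^{k+m}$.

Next, $x^{1-1/\lambda}\le e^cx$ whenever $x\ge N^{-c}$. Apply this with $x=(|\Gamma|+N^{-4k})(R^3r^3)^m$ and $c=4(k+m)$. Together with (11), it gives

$$\mathbb E[\mathbf 1_{\Omega_t}\Pi_hY]\le C^{k+m}\big(|\Gamma|+N^{-4k}\big)(R^3r^3)^m.$$

*Step 4: counting.* The number of pairs $(h,\pi)$ with $|I|=m$ is at most

$$\frac{N^m}{m!}M^m(k+m)^m\le e^{k+m}(NM)^m.$$

Also $NMR^3r^3\le CR^4Nr^2=CR^4\delta$. So (9) is at most $C^k(|\Gamma|+N^{-4k})\vartheta^m$ for a suitable $C_1$. Summing the geometric series finishes the proof. ∎

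**Corollary 6.** *Let $t\le T$.*

*(a) For $S=\{i,j\}$ with $i\ne j$, $\varepsilon\ge b$ and $m\ge0$,*

$$\mathbb P\big(\Omega_t,\ |X_i(t)-X_j(t)|\le\varepsilon,\ |I|\ge m\big)\le CR^9\varepsilon^3\vartheta^m.$$

*(b) For a Borel set $\Gamma\subset\mathbb R^6$, let $\nu=\#\{j:Z_j(t)\in\Gamma\}$. Then*

$$\mathbb P\big(\Omega_t,\ \nu\ge C_2N|\Gamma|+\log^2N\big)\le C\,2^{-\log^2N}.$$

*Proof.* In (a), (B1) confines the pair to a set of volume at most $CR^9\varepsilon^3$, and $N^{-8}\le\varepsilon^3$.

For (b), $2^\nu$ counts the sets of particles that lie entirely in $\Gamma$. Hence

$$\mathbb E[\mathbf 1_{\Omega_t}2^\nu]\le\sum_{k\ge0}\frac{N^k}{k!}C^k(|\Gamma|+N^{-4})^k\le Ce^{CN|\Gamma|}.$$

Apply Markov's inequality. ∎

## 4. An event of high probability

Call a history *tame* if $|I|<60$ and $w(h)\ge N^{-120}$.

Call particle $i$ *bad* if

$$J_i:=\int_0^T\mathbf 1_{\Omega_t}\frac1N\sum_{j\ne i}\frac{\mathbf 1_{|X_i-X_j|\le\delta^4}}{|X_i-X_j|^2}\,dt>\delta,$$

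and *good* otherwise.

Let $H(z_1,z_2)=\frac12(|v_1|^2+|v_2|^2)+\frac1N\Phi(x_1-x_2)$. Let $\Gamma_*\subset\mathbb R^{12}$ be defined by

$$|x_1+x_2|,\ |v_1+v_2|\le C_3L,\qquad |x_1-x_2|\le3b,\qquad |v_1-v_2|\le2R,\qquad |H|\le C_3RL.$$

The constant $C_3$ is fixed in Section 5.2.

For fixed $x_1$, $x_2$ and $v_1+v_2$, the last condition confines $|v_1-v_2|^2$ to an interval of length $CRL$. So $v_1-v_2$ lies in a set of volume at most $CR^2L$, and

$$|\Gamma_*|\le CL^7R^2b^3. \tag{13}$$

Among the times $t$ at which $\Omega_t$ holds, define two sets:

- $\mathcal T_1$ consists of the times at which some pair is within distance $1/N$.
- $\mathcal T_2$ consists of the times at which some pair $i\ne j$ satisfies one of two conditions. Either $(Z_i,Z_j)(t)\in\Gamma_*$, or $|X_i(t)-X_j(t)|\le3b$ and the trivial history of $(\{i,j\},t)$ has $w<1/2$.

Finally, let $\mathbb T=N^{-2}\mathbb Z\cap[0,T]$.

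**Lemma 7.** *For a suitable $C_0$, the following statements all hold with probability at least $1-CL^9/R$.*

**(G1)** *All initial distances exceed $4/N$. For all $i$ and $t\le T$,*

$$|\bar Z_i(t)|\le L-1,\qquad |B_i(t)|\le L,\qquad \Big|\int_0^t\mathbf 1_{|V_i|\le R}V_i\cdot dB_i\Big|\le RL.$$

**(G2)** *Whenever $\Omega_t$ holds, $D(t)\le CR^3$, and for all $x$ and $\varepsilon\ge\delta$,*

$$\#\{j:|X_j(t)-x|\le\varepsilon,\ |V_j(t)|\le L\}\le CL^3N\varepsilon^3.$$

**(G3)** *$D(0)\le R$. For all $t\le T$, $x$ and $\varepsilon\ge\delta$,*

$$\#\{j:|\bar X_j(t)-x|\le\varepsilon\}\le CN\varepsilon^3,\qquad \Big|\frac1N\sum_jK_\delta(x-\bar X_j(t))-E_t^\delta(x)\Big|\le2\delta.$$

**(G4)** *At most $R^{10}\delta^3N$ particles are bad.*

**(G5)** *For every $i$, and every $t\in\mathbb T$ at which $\Omega_t$ holds, $(\{i\},t)$ has a tame history.*

**(G6)** *$|\mathcal T_1|\le R^{-2}$ and $|\mathcal T_2|<b/R$.*

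*Proof.* **(G1).** The condition on initial distances fails with probability at most $C/N$. We have $\sup|\bar Z_i|\le C(1+|Z_i(0)|+\sup|B_i|)$, which has Gaussian tails. The stochastic integral has quadratic variation at most $R^2T$. For large $C_0$, the exponential martingale inequality and a union bound give failure probability at most $C/N$.

**(G2).** On $\Omega_t$ the drift in (7) is at most $CR+R^4/(Nb^2)\le CNR^8$. Let $t'$ be the last point of $\mathbb T$ not exceeding $t$. On $\Omega_t$ and under (G1),

$$|X_j(t)-X_j(t')|\le\ell,\qquad |V_j(t)-V_j(t')|\le CL. \tag{14}$$

Apply Corollary 6(b), at all times in $\mathbb T$, to the sets

$$B(y,4\ell)\times B(0,R)\quad(y\in\ell\mathbb Z^3),\qquad B(y,3\delta)\times B(0,CL)\quad(y\in\delta\mathbb Z^3),$$

with $|y|\le2R$. There are polynomially many such events, so the total failure probability is at most $1/N$. By (14), this gives the bound on $D$ and the count for $\varepsilon=\delta$. A larger ball is covered by $C(\varepsilon/\delta)^3$ balls of radius $\delta$.

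**(G3).** The $\bar X_j(t)$ are independent with density at most $A$. So the number $\nu$ of them in a set $U$ satisfies $\mathbb E2^\nu\le e^{AN|U|}$. The count and the bound on $D(0)$ follow as in (G2).

For fixed $(t,x)$, we have $|K_\delta|\le\delta^{-2}$. By Hoeffding's inequality, the field error exceeds $\delta$ with probability at most $6\exp(-N\delta^6/C)=6\exp(-N^{1/3}/C)$. Take a union bound over $t\in\mathbb T$ and $x\in N^{-2}\mathbb Z^3$ with $|x|\le2N$.

Under (G1), the error is $CL\delta^{-3}$-Lipschitz in $(t,x)$. For $|x|\ge N$ both of its terms are $O(1/N)$, by (G1) and the Gaussian tails of $\bar X$. This extends the bound to all $(t,x)$.

**(G4).** Apply Corollary 6(a) with $m=0$ on dyadic shells between $b$ and $\delta^4$. This gives $\mathbb EJ_i\le CR^9\delta^4$. The expected number of bad particles is therefore at most $CR^9\delta^3N$, and (G4) fails with probability at most $C/R$.

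**(G5).** For one root, Proposition 5 gives $\mathbb P(\Omega_t,|I|\ge60)\le CR^6N^{-5}$. Use Markov's inequality and a union bound over the $CN^3$ pairs $(i,t)$. Outside an event of probability $CR^6N^{-2}$, whenever $\Omega_t$ holds the histories with $|I|<60$ have total weight at least $1/2$. There are at most $(1+NM)^{59}\le N^{118}$ of them, so one is tame.

**(G6).** Corollary 6(a) gives $\mathbb E|\mathcal T_1|\le CR^9/N$. So the first bound fails with probability at most $CR^{11}/N$.

If the trivial history has $w<1/2$, then $|I|\ge1$ has conditional probability greater than $1/2$. Proposition 5, Corollary 6(a) with $m=1$, and (13) therefore give

$$\mathbb E|\mathcal T_2|\le CN^2\big(L^7R^2b^3+R^9b^3\vartheta\big)\le CN^2L^7R^2b^3.$$

The second bound thus fails with probability at most $CL^7R^3(Nb)^2=CL^9/R$. ∎

## 5. Proof of Theorem 1

In Sections 5.1–5.4 we work on the event of Lemma 7. We show that whenever $\Omega_t$ holds, (B1)–(B4) are strict at time $t$. For (B3), this is (G2).

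First we record a consequence of tameness. Assume $\Omega_t$, and let $h$ be a tame history of $(S,t)$ with $|S|\le2$. By (8), $Q_h\le120\log N$. Lemma 4 then gives

$$\sum_{i\in S_1}\int_0^t|g_i|^2ds\le\delta^2. \tag{15}$$

By (7) and (B2), for $i\in S_n$ and $s\in(t_{n-1},t_n]$,

$$dV_i=\Big(\frac1N\sum_{j\in S_n\setminus\{i\}}K(X_i-X_j)+F_i-\beta V_i\Big)ds+\sigma\,dB_i,\qquad \int_0^{\tau_i}|F_i|\,ds\le C. \tag{16}$$

Here $F_i=E^\ell_s(X_i)+e_s(X_i)+g_i-\frac1N\sum_{j\in S_n}K_\ell(X_i-X_j)$, and the last term is at most $61/(N\ell^2)\le1$ in norm.

Itô's formula for $|V_i|^2$ holds almost surely for all $i$ and all times at once. We may therefore use it along a history chosen after seeing the trajectories.

### 5.1. The size bound (B1)

First let $t\in\mathbb T$, and take a tame history of $(\{i\},t)$. Apply Itô's formula to $\frac12|V_j|^2$ on $[0,\tau_j]$, use (16), and sum over $j\in S_1$.

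The mutual forces of a pair $j,j'$ contribute

$$-\frac1N\Big[\Phi(X_j-X_{j'})\Big]_0^{\tau_j\wedge\tau_{j'}}.$$

By (B2), this is at most $2/(Nb)=2R^2/L$ in absolute value. Friction contributes a nonpositive term. The initial energies, the forces $F_j$, the martingales and the Itô corrections contribute at most $C(L^2+RL)$. Hence $|V_i(t)|^2\le CR^2/L$.

By (14), $|V_i(t)|\le CR/\sqrt L$ at every time at which $\Omega_t$ holds. Integrating in time gives $|Z_i(t)|\le CR/\sqrt L<R$.

### 5.2. The separation bound (B2)

Suppose that $\Omega_{t_*}$ holds and $|X_i(t_*)-X_j(t_*)|=b$. Relative speeds are at most $2R$, and the initial distance exceeds $4/N>3b$. Hence $t_*>b/R$, and

$$|X_i(t)-X_j(t)|\le3b\qquad\text{for }t\in[t_*-b/R,\,t_*].$$

We show that every such $t$ lies in $\mathcal T_2$, which contradicts (G6).

If the trivial history of $(\{i,j\},t)$ has $w<1/2$, then $t\in\mathcal T_2$ by definition. Otherwise that history is tame, and (16) holds for the pair on $[0,t]$.

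The mutual force cancels in the equation for $V_i+V_j$. By (G1) and Gronwall's lemma, $|V_i+V_j|$ and $|X_i+X_j|$ are at most $CL$ on $[0,t]$.

The pair energy $H=H(Z_i,Z_j)$ satisfies

$$dH=\Big(V_i\cdot F_i+V_j\cdot F_j-2\beta H+\frac{2\beta}N\Phi(X_i-X_j)+3\sigma^2\Big)ds+\sigma\big(V_i\cdot dB_i+V_j\cdot dB_j\big).$$

We have $|H(0)|\le L^2+1$ and, by (B2) and (G6),

$$\frac1N\int_0^t|\Phi(X_i-X_j)|\,ds\le T+\frac{|\mathcal T_1|}{Nb}\le T+1.$$

Together with (16), (B1) and (G1), Gronwall's lemma gives $|H(t)|\le CRL$.

None of these constants depends on $C_3$. Choosing $C_3$ larger than all of them gives $(Z_i,Z_j)(t)\in\Gamma_*$, so $t\in\mathcal T_2$.

### 5.3. The field bound (B4)

Assume $\Omega_t$. For $s\le t$ put

$$\xi(s)=\max_{i\text{ good}}|X_i(s)-\bar X_i(s)|,\qquad \eta(s)=\max_{i\text{ good}}|V_i(s)-\bar V_i(s)|.$$

Let $\hat t\le t$ be the largest time such that $\eta\le1$ on $[0,\hat t]$, and let $s\le\hat t$. By (G1), good particles satisfy $|V_j(s)|\le L$.

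By (B3), a ball of radius $\varepsilon\ge\ell$ contains at most $CR^4N\varepsilon^3$ particles. Summing over dyadic shells gives

$$\frac1N\sum_j|K_\ell-K_\delta|(x-X_j)\le CR^4\delta.$$

With (6) and (G3), this yields

$$\|e_s\|_\infty\le CR^4\delta+\sup_x\frac1N\sum_j\big|K_\delta(x-X_j)-K_\delta(x-\bar X_j)\big|. \tag{17}$$

Split the last sum into three parts.

- Bad particles contribute at most $2\delta^{-2}R^{10}\delta^3=2R^{10}\delta$, by (G4).
- Good particles with $|x-\bar X_j|\ge2(\xi+\delta)$ satisfy $|x-X_j|\ge|x-\bar X_j|/2$. By (5), (G3) and dyadic summation, they contribute at most $C\xi\log N$.
- For the remaining good particles, both $X_j$ and $\bar X_j$ lie within $3(\xi+\delta)$ of $x$. Bound the two kernels separately. By (G2), (G3) and dyadic summation, these particles contribute at most $CL^3(\xi+\delta)$.

Therefore

$$\|e_s\|_\infty\le CL^3\xi(s)+CR^{10}\delta. \tag{18}$$

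For a good particle $i$, separate the distances below and above $\delta^4$. By (B3),

$$\int_0^t\frac1N\sum_j|G(X_i-X_j)|\,ds\le\delta+\frac{TR^4}{N\delta^8}\le CR^4\delta.$$

Subtract (4) from (7). The noise cancels, and the friction is removed by an integrating factor. Using (6) and (18), we get

$$\eta(s)\le CR^{10}\delta+CL^3\int_0^s\xi,\qquad \xi(s)\le\int_0^s\eta.$$

Apply Gronwall's lemma to $\eta+L^{3/2}\xi$. Since $L^{3/2}=O((\log N)^{3/4})$,

$$\eta(s)+L^{3/2}\xi(s)\le CR^{10}\delta\,e^{CL^{3/2}}\le R^{21/2}\delta<1. \tag{19}$$

Thus $\hat t=t$. By (18) and (19), $\|e_t\|_\infty<R^{11}\delta$.

### 5.4. Proof of (i)

At time $0$, (B1)–(B3) follow from (G1) and (G3). Condition (B4) follows from (17), whose derivation used only (B3), (G3) and (6), and whose last sum vanishes at time $0$. So $\Omega_0$ holds.

By continuity there is a largest $t\le T$ at which $\Omega_t$ holds. All four inequalities are strict at that time, so it equals $T$. Hence

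$$\mathbb P(\Omega_T^c)\le CL^9/R. \tag{20}$$

On $\Omega_T$ the process $Z$ solves the original system (1), and all distances are at least $b\ge N^{-1-2a}$. On the event of Lemma 7, (19), (G4), (B1) and (G1) give

$$\frac1N\sum_i\sup_{t\le T}|Z_i-\bar Z_i|\le R^{21/2}\delta+2R\cdot R^{10}\delta^3\le R^{11}\delta.$$

Since $CL^9/R\le N^{-a/2}$, this proves (i).

### 5.5. Proof of (ii)

Let $\mathcal E$ be the event that $\Omega_T$ holds and that, for each $i\le k$, the trivial history of $(\{i\},T)$ has $w\ge1/2$. By (20), Proposition 5 and Markov's inequality,

$$\mathbb P(\mathcal E^c)\le CL^9/R+CkR^6\vartheta\le CkL^9/R.$$

Put $U_i=\frac1N\sum_jK_b(X_i-X_j)-E_t(X_i)$. For the trivial history of $(\{i\},T)$ we have $U_i=(E^\ell_t-E_t+e_t)(X_i)+g_i$. So on $\mathcal E$, (6), (B4) and (15) give

$$\int_0^T|U_i|^2dt\le C_4R^{22}\delta^2\le C_4\sigma^2R^{-2}.$$

Let $\tau$ be the first time at which $\sum_{i\le k}\int_0^t|U_i|^2$ reaches $2C_4k\sigma^2R^{-2}$, with $\tau=T$ if there is none. For $i\le k$, let $\hat Z_i$ equal $Z_i$ up to time $\tau$ and then follow (4), with the given field $E$ and noise $B_i$. On $\mathcal E$, the paths $\hat Z_i$ coincide with those of (1).

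The $\hat Z_i$ solve (4) with the additional drifts $U_i\mathbf 1_{t\le\tau}$. Girsanov's theorem removes these drifts. It gives a measure $\hat{\mathbb P}$ under which $(\hat Z_1,\dots,\hat Z_k)$ has law $\mathrm{Law}(\bar Z)^{\otimes k}$, and

$$\mathrm{Ent}(\mathbb P\,|\,\hat{\mathbb P})=\frac1{2\sigma^2}\,\mathbb E\sum_{i\le k}\int_0^\tau|U_i|^2dt\le C_4kR^{-2}.$$

By Pinsker's inequality, the distance in (ii) is at most $\mathbb P(\mathcal E^c)+C\sqrt k/R\le kN^{-a/2}$. ∎

## 6. Proofs of the corollaries

We use Bouchut's existence theorem [2]:

> Let $\sigma>0$, $\beta\ge0$ and $\kappa=\pm1$. Let $0\le f_0\in L^1\cap L^\infty$ have a finite velocity moment of some order greater than $6$. Then (2) has a global solution $f\in C([0,\infty);L^1)$ with $E\in L^\infty([0,T]\times\mathbb R^3)$ for every $T$.

For $\psi(v)=(1+|v|^2)^{-2}$, the functions $|\nabla\psi|$, $|v\cdot\nabla\psi|$ and $|\Delta\psi|$ are bounded by a multiple of $\psi$. So $ce^{ct}\psi$ is a supersolution of the linear equation (2) with given bounded $E$, for large $c$. By (3) and the maximum principle, for $T'\le T$,

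$$\sup_{t\le T'}\|E_t\|_\infty\le A'\quad\Longrightarrow\quad\sup_{t\le T'}\|\rho_t\|_\infty\le C(A,A',T), \tag{21}$$

uniformly in $\sigma,\beta\le A$. By uniqueness for the linear equation, $f_t$ is the law of the solution of (4). Thus $f$ is a bounded solution.

**Proof of Corollary 2.** Enlarge $A$ so that it bounds $\sigma$, $\beta$ and $\sup_{t\le T}\|\rho_t\|_\infty$. Then apply Theorem 1. ∎

**Proof of Corollary 3.** We need a density bound that is uniform as $\sigma,\beta\to0$. In this proof, constants may also depend on $f^\circ$.

Let $X,Y$ be random vectors with bounded densities $\rho,\rho'$. For $0<\varepsilon\le1/2$,

$$\|K*\rho-K*\rho'\|_\infty\le C\big(\varepsilon+\varepsilon^{-3}\,\mathbb E|X-Y|\big), \tag{22}$$

$$\mathbb E\big|K*\rho(X)-K*\rho'(Y)\big|\le C\big(\varepsilon+\log(1/\varepsilon)\,\mathbb E|X-Y|\big), \tag{23}$$

where $C$ depends on the density bounds. To see this, replace $K$ by $K_\varepsilon$ at cost $C\varepsilon$. Then (22) follows from the Lipschitz bound on $K_\varepsilon$. For (23), take an independent copy $(X',Y')$, apply (5) to $K_\varepsilon(X-X')-K_\varepsilon(Y-Y')$, and integrate over one copy at a time. In particular, (22) shows that $t\mapsto E_t$ is continuous in the uniform norm for every bounded solution.

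Let $\varepsilon=\sigma+\beta$ be small, with $\sigma>0$. Let $Z^\circ$ be the Vlasov–Poisson characteristic started at $\bar Z(0)$, and let $E^\circ$ be the field of $f^\circ$. Let $T'\le T$ be the largest time such that $\|E_t-E^\circ_t\|_\infty\le1$ on $[0,T']$. By (21), the densities are bounded on $[0,T']$ independently of $\varepsilon$.

Put $\xi(t)=\mathbb E\sup_{s\le t}|\bar X-X^\circ|$ and $\eta(t)=\mathbb E\sup_{s\le t}|\bar V-V^\circ|$. By (23), for $t\le T'$,

$$\eta(t)\le C\varepsilon+C\log(1/\varepsilon)\int_0^t\xi,\qquad \xi(t)\le\int_0^t\eta.$$

Hence, for small $\varepsilon$,

$$\xi(T')+\eta(T')\le C\varepsilon\,e^{C\sqrt{\log(1/\varepsilon)}}\le\varepsilon^{1/2}. \tag{24}$$

Now use (22) with $\varepsilon^{1/8}$ in place of $\varepsilon$. It gives $\|E_t-E_t^\circ\|_\infty\le C\varepsilon^{1/8}<1$ on $[0,T']$. Thus $T'=T$, and the density bound is uniform.

Choose $a\le1/200$ with $12a\le1/9-\gamma$. Theorem 1 then applies to $(\sigma_N,\beta_N)$ with a constant $A$ independent of $N$. Let $Z_i^\circ$ be the Vlasov–Poisson characteristic started at $Z_i(0)$. Theorem 1(i) and (24) give

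$$\frac1N\sum_i\sup_{t\le T}|Z_i(t)-Z_i^\circ(t)|\to0\quad\text{in probability.}$$

The paths $Z_i^\circ$ are i.i.d. in $C([0,T];\mathbb R^6)$ with a finite first moment. By the law of large numbers, their empirical measure converges to their law in $\mathcal W_1$. Projecting to time $t$ finishes the proof. ∎
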